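\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sig}{\Sigma}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\zb}{\bar z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title[A sharp Onofri inequality via holomorphic moments]{A sharp Onofri inequality via holomorphic moments, with applications to singular Liouville equations and electroweak vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Onofri's inequality holds on every compact conical surface of curvature at least one, for all genera and all cone angles, once finitely many holomorphic moments of the conformal volume are fixed. More generally, every solution of a singular Liouville equation is an absolute minimizer among the functions with the same moments, and the equation is globally equivalent to a variational problem in finite dimension. We deduce a classification of all periodic self-dual electroweak vortices. We also show that the necessary condition of Spruck and Yang for the existence of such vortices at prescribed points is not sufficient.
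\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\Sig$ be a compact connected Riemann surface with a smooth conformal metric $g$. This paper concerns the equation
\begin{equation}\label{eq:main}
-\Delta_g u=\rho\left(\frac{\tilde h e^{2u}}{\int_\Sig \tilde h e^{2u}dV_g}-a\right),\qquad\quad \int_\Sig a\,dV_g=1 .
\end{equation}
The number $\rho$ is positive and $a$ is smooth. The weight $\tilde h$ is smooth and positive outside finitely many points $p_1,\dots,p_m$. In a coordinate centered at $p_j$ it equals $|z|^{2\alpha_j}$ times a smooth positive function, with $\alpha_j>-1$. Solutions, always taken up to additive constants, are the critical points in $H^1(\Sig)$ of
$$
I(u)=\int_\Sig|\n u|^2dV_g+2\rho\int_\Sig a u\,dV_g-\rho\log\int_\Sig\tilde h e^{2u}dV_g .
$$

Equation \eqref{eq:main} describes metrics with prescribed positive curvature and cone angles $2\pi(1+\alpha_j)$, see \cite{tro,ere}. It also underlies the vortex equations of electroweak and Chern--Simons theory, see \cite{bt,yang}. The functional $I$ is coercive for $\rho<4\pi\min_j\{1,1+\alpha_j\}$, and it is unbounded from below beyond this value. There, solutions have been found by min-max arguments \cite{bdm,bm} and by degree theory \cite{cl}, provided $\rho$ avoids a discrete set of \emph{resonant} values at which compactness may fail \cite{bt}.

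Our starting point is an inequality of Bartolucci and Malchiodi \cite{bm}. They considered the disc with a singularity of order $\alpha$ at its center, and assumed that the first $k$ moments of the angular distribution of $\tilde he^{2u}$ vanish. They proved that the Moser--Trudinger constant then improves by any factor smaller than $\min\{1+k,1+\alpha\}$. Like the inequalities of Aubin \cite{aub} and of Chang and Hang \cite{ch} on the sphere, this one contains an unspecified additive constant. It therefore describes $I$ at very low levels, but not at the level of a solution. Exact inequalities are known on the round sphere \cite{ono,gm} and, under holomorphic moment conditions, on the CR sphere \cite{ls}. For positive $\alpha_j$ they are known at the coercivity threshold \cite{man}, and beyond it for radial functions or with an additional angular term in the energy \cite{det}.

\medskip

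\noindent Our first result is an exact inequality with no restriction on genus, angles or symmetry. Recall that a conical metric of constant positive curvature is \emph{coaxial} if the monodromy of its developing map fixes a point of the sphere.

\begin{thm}\label{t:onofri}
Let $g_0$ be a conformal metric on $\Sig$, smooth outside $p_1,\dots,p_m$, and equal near $p_j$ to $|z|^{2\alpha_j}e^{2f_j}|dz|^2$ with $f_j$ continuous and $\alpha_j>-1$. Assume that its curvature is bounded and at least $1$, and let $dA$ be its area form. Then
\begin{equation}\label{eq:onofri}
\log\fint_\Sig e^{2u}dA\le\fint_\Sig|\n u|_{g_0}^2dA+2\fint_\Sig u\,dA
\end{equation}
for every $u\in H^1(\Sig)$ such that
\begin{equation}\label{eq:mom}
\frac{\int_\Sig fe^{2u}dA}{\int_\Sig e^{2u}dA}=\fint_\Sig f\,dA\qquad\text{for all meromorphic $f$ with }\ (f)\ge-\sum_j\lceil\alpha_j\rceil p_j .
\end{equation}
Equality forces $u$ to be constant, unless $g_0$ is a coaxial metric of curvature $1$. In that case a function satisfying \eqref{eq:mom} gives equality exactly when $e^{2u}g_0$ has constant curvature.
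\end{thm}

By the Riemann--Roch theorem, \eqref{eq:mom} consists of $\sum_j\lceil\alpha_j\rceil-\operatorname{genus}(\Sig)$ complex conditions. If no angle exceeds $2\pi$ there are none, and for the round sphere \eqref{eq:onofri} is Onofri's inequality. In the setting of \cite{bm} we obtain the following.

\begin{cor}\label{c:disc}
Let $B$ be the unit disc and $\alpha>0$. If $u\in H^1_0(B)$ and $\int_Bz^j|z|^{2\alpha}e^{2u}=0$ for $0<|j|\le\lceil\alpha\rceil$, then
$$
\log\left(1+\frac{1+\alpha}{\pi}\int_B|z|^{2\alpha}e^{2u}\right)\le1+\frac{1}{4\pi(1+\alpha)}\int_B|\n u|^2 .
$$
Neither constant on the right can be lowered.
\end{cor}

\noindent The same principle holds for every equation \eqref{eq:main}. Write $dd^cf=\frac1{4\pi}\Delta_gf\,dV_g$ and $b_j=\lceil\alpha_j\rceil-\alpha_j\in[0,1)$. A \emph{model} of \eqref{eq:main} consists of a holomorphic line bundle $L$, a singular Hermitian metric $e^{-\phi}$ on $L$, and an element $s$ of $\V=H^0(\Sig,K_\Sig\otimes L)^r$ for some $r\ge1$, such that
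\begin{equation}\label{eq:model}
\tilde h\,dV_g=|s|^2e^{-\phi},\qquad\quad dd^c\phi=\frac{\rho}{2\pi}\,a\,dV_g+\eta+\sum_jb_j\delta_{p_j}.
\end{equation}
Here $\eta$ is a non-negative $2$-form, and we require $\eta\not\equiv0$ if $r>1$. Each $u\in H^1(\Sig)$ defines a Hermitian product $\langle t,t'\rangle_u=\int_\Sig t\cdot\overline{t'}\,e^{2u-\phi}$ on $\V$. The \emph{moments} of $u$ are the linear form
$$
\xi_u=\frac{\langle\,\cdot\,,s\rangle_u}{\|s\|_u^2}\ \in\ \A:=\{\xi\in\V^*:\ \xi(s)=1\}.
$$
For an effective divisor $Z$, let $\V(-Z)$ be the space of elements of $\V$ vanishing on $Z$. We define the \emph{weights} of $Z$ and of $\xi\in\V^*$ by
$$
w(Z)=\deg Z-\sum_{p_j\in Z}b_j,\qquad\quad w(\xi)=\min\{w(Z):\ \xi=0\text{ on }\V(-Z)\},
$$
and we set $\U=\{\xi\in\A:\ 4\pi w(\xi)>\rho\}$.

\begin{thm}\label{t:red}
Every equation \eqref{eq:main} has a model with $\eta\not\equiv0$. In any model the following holds.
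\begin{enumerate}
\item[(i)] If $u_0$ is a solution, then $I(u)\ge I(u_0)$ for all $u$ with $\xi_u=\xi_{u_0}$.
\item[(ii)] The set $\U$ is Zariski open in $\A$, possibly empty. It contains the moments of every solution $u_0$, unless $\eta\equiv0$ and $\tilde he^{2u_0}g$ is a coaxial metric of constant curvature.
\item[(iii)] There is a real analytic function $M:\U\to\R$ with $I(u)\ge M(\xi_u)$ whenever $\xi_u\in\U$. The map $u\mapsto\xi_u$ is a bijection from the solutions with moments in $\U$ onto the critical points of $M$. It preserves critical values, Morse indices and nullities.
\end{enumerate}
\end{thm}

\noindent The reduction is global, and resonant values of $\rho$ are allowed.

\medskip

\noindent We apply these results to the electroweak condensates of Ambj{\o}rn and Olesen \cite{ao}. Let $\Sig$ be a flat torus, let $\vartheta\in(0,\frac\pi2)$ be the Weinberg angle, and put $c=\cos^2\vartheta$. In suitable units, the densities $U$ of the $W$ boson and $H$ of the Higgs field satisfy (see \cite{sy})
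\begin{equation}\label{eq:ew}
-\Delta\log U=U+H-4\pi\sum_{l=1}^N\delta_{z_l},\qquad\quad\Delta\log H=\frac{H-1}{2c}+\frac U2 .
\end{equation}
The vortex points $z_l$ may coincide. Integration gives $\int U=8\pi\lambda$ and $\int H=4\pi N-8\pi\lambda$, with $\lambda$ as below. Hence a solution can exist only if
\begin{equation}\label{eq:nec}
0<\lambda<\frac N2,\qquad\text{where}\quad\lambda=\frac{4\pi N-|\Sig|}{8\pi\sin^2\vartheta}.
\end{equation}
Spruck and Yang \cite{sy} found this condition and proved that it is sufficient for $N\le2$. This raised the question whether it is always sufficient, see also \cite[Chapter 4]{yang}. Existence for $\lambda\notin\Z$ was obtained in \cite{bt} for $N=3,4$, and in \cite{bd} for all $N$. The resonant case $\lambda\in\Z$ remained open. We show that for every $\lambda$ the solutions are classified by their moments, whereas at resonance their vortex points cannot be prescribed freely.

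\begin{thm}\label{t:class}
Assume \eqref{eq:nec}, and let $L$ be a line bundle of degree $N$. To a solution of \eqref{eq:ew} whose vortex points are the zeros of some $t\in H^0(\Sig,L)$, associate the linear form $\xi(t')=\int_\Sig(t'/t)\,U$. This defines a bijection from the set of all such solutions onto
$$
\big\{[\xi]\in\mathbb P(H^0(\Sig,L)^*):\ \xi\ne0\text{ on }H^0(\Sig,L(-Z))\text{ for all }Z\ge0\text{ with }\deg Z\le\lambda\big\},
$$
a non-empty Zariski open subset of $\C\mathbb P^{N-1}$. In particular, for $N=1$ there is exactly one solution with a given vortex point.
\end{thm}

\begin{thm}\label{t:nonex}
For every $\vartheta$ and every integer $k\ge1$ there exists $N_0>2k$ with the following property. If $N\ge N_0$ and $\Sig$ is the square torus for which $\lambda=k$, then \eqref{eq:ew} has no solution with $z_1=\dots=z_N$. Hence \eqref{eq:nec} is not sufficient for existence.
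\end{thm}

\begin{rem}
(a) The moments in Corollary \ref{c:disc} are not the angular ones of \cite{bm}, so the corollary is an exact counterpart of that inequality and does not contain it. Theorem \ref{t:red} does not by itself decide whether $M$ has a critical point.

(b) The closest earlier work comes from complex geometry. A form $\xi$ defines an extension of holomorphic bundles, and $4\pi w(\xi)>\rho$ is a stability condition for it. Suppose $r=1$, the $\alpha_j$ are integers and $\eta$ is a multiple of the area form. Then Theorem \ref{t:dual} below is a scalar version of the Hitchin--Kobayashi correspondence for extensions \cite{bg,duw}. For $\eta=0$ this correspondence was applied by Li, Song and Xu \cite{lsx} to spherical metrics with angles in $2\pi\Z$. A related functional is studied in \cite{hlt}. Berman \cite{ber} obtained sharp inequalities for Gram determinants on $H^0(K_\Sig\otimes L)$ from Berndtsson's convexity theorem \cite{bo}, which also suggested part (i) of Theorem \ref{t:red}. The sets in Theorem \ref{t:class} occur in Thaddeus' study of stable pairs \cite{tha}. Our proofs do not use these theories.

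(c) For the scalar curvature equation on rectangular tori, non-existence at resonance was proved in \cite{zl} by means of linear differential equations in the complex domain. Our argument for \eqref{eq:ew} is different.
\end{rem}

\noindent The proofs rest on a functional $J(u,\xi)$ whose minimum in $\xi$ is $I(u)$. We show that it can also be minimized in $u$, and this defines $M$. Two pointwise identities imply that $J(\cdot,\xi)$ has no critical point if $4\pi w(\xi)<\rho$, and at most one if $4\pi w(\xi)>\rho$. In the second case an improved Moser--Trudinger inequality makes it coercive. For Theorem \ref{t:nonex} we let $N\to\infty$. The mass of $U$ gathers at three points. Two of them carry multiples of $8\pi$ up to a negligible error, and the third carries strictly less than $8\pi$.

Section \ref{s:pr} collects standard tools and introduces $J$. Section \ref{s:mom} contains the two identities. In Section \ref{s:im} we prove the improved inequality, Theorems \ref{t:onofri} and \ref{t:red}, and Corollary \ref{c:disc}. Section \ref{s:ex} treats the electroweak system.

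\section{Notation and preliminaries}\label{s:pr}

\noindent We set $P=\{p_1,\dots,p_m\}$, $b_{p_j}=b_j$, and $b_p=0$ for $p\notin P$. We write $\omega=dV_g/|\Sig|$ and $\bar u=\int u\,\omega$. In a chart, $d^2z$ is Lebesgue measure, so $dd^cf=\frac1\pi f_{z\zb}\,d^2z$ and $dd^c\log|z|^2=\delta_0$. An element of $\V$ is locally $t=(t_1,\dots,t_r)\,dz$, and $|t|^2e^{-\phi}$ denotes the measure $\sum|t_i|^2e^{-\phi}d^2z$. The letter $C$ stands for constants which may change from line to line.

From now on we allow $a\,dV_g$ and $\eta$ to be smooth only outside $P$, with densities in $L^q$ for some $q>1$. By \eqref{eq:model}, $\phi-b_p\log|z|^2$ is then continuous near each point $p$.

\subsection{Some standard estimates}

The first lemma follows from Jensen's inequality and the Riesz decomposition, as in \cite{brm}.

\begin{lem}\label{l:jensen}
Let $q\ge1$ and $\mu<1/q$. As $\nu$ ranges over positive measures of mass at most $\mu$ on a fixed disc, the functions $\exp(-\int\log|z-z'|^2d\nu(z'))$ are bounded in $L^q$ of that disc. Consequently, if subharmonic functions $f_n$ converge to $f$ in $L^1_{loc}$ and $dd^cf(\{p\})<1/q$, then for $n$ large $e^{-f_n}$ is bounded in $L^q$ near $p$.
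\end{lem}

\noindent The second is Serre duality. Its local bounds hold because $\zeta$ differs from the Cauchy transform of $\beta$ by a holomorphic function.

\begin{lem}\label{l:serre}
Let $E$ be a holomorphic line bundle, and let $\beta$ be an $E$-valued $(0,1)$-form in $L^q$, $1<q<\infty$. If $\int_\Sig t\wedge\beta=0$ for all $t\in H^0(K_\Sig\otimes E^{-1})$, then $\beta=\bar\partial\zeta$ for a section $\zeta$ of class $W^{1,q}$. Moreover, let $0\le b<1$. If $\beta=O(|z|^{-2b})$ near a point, then $\zeta=O(|z|^{-b})$ there. If $\beta=O(|z|^{1-2b})$, then $\zeta$ is bounded there.
\end{lem}

\noindent The third is H\"ormander's estimate for singular metrics, see \cite{dem}.

\begin{lem}\label{l:horm}
Let $e^{-\Psi}$ be a singular metric on $L$ with $dd^c\Psi\ge\Omega$, where $\Omega$ is a smooth positive area form. For every $L$-valued $(1,1)$-form $F$ for which the right-hand side below is finite, there is an $L$-valued $(1,0)$-form $f$ with $\bar\partial f=F$ and
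$$
\int_\Sig|f|^2e^{-\Psi}\le C\int_\Sig|F/\Omega|^2e^{-\Psi}\,\Omega,
$$
where $C$ is a universal constant.
\end{lem}

\subsection{Existence of models}\label{ss:mod}

Let $L_0=K_\Sig^{-1}\otimes\mathcal O(\sum\lceil\alpha_j\rceil p_j)$, and let $s_0$ be a section of $K_\Sig\otimes L_0$ with divisor $\sum\lceil\alpha_j\rceil p_j$. Define $\phi_0$ by $\tilde h\,dV_g=|s_0|^2e^{-\phi_0}$. For the data of \eqref{eq:main}, the second identity in \eqref{eq:model} holds with a smooth form $\eta_0$. If $\eta_0\ge0$, we call $(L_0,\phi_0,s_0)$ the \emph{minimal model}.

In general, let $\sigma$ be a vector of sections of a very ample bundle $L_1$ which embeds $\Sig$, so that $dd^c\log|\sigma|^2>0$. Put
$$
L=L_0\otimes L_1^n,\qquad s=s_0\otimes\sigma^{\otimes n},\qquad\phi=\phi_0+n\log|\sigma|^2 .
$$
For $n$ large this is a model, with $\eta=\eta_0+n\,dd^c\log|\sigma|^2>0$.

\subsection{A functional of two variables}\label{ss:J}

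For $\xi\in\V^*\setminus\{0\}$ let $\|\xi\|_u$ be the dual norm, and define
$$
J(u,\xi)=\int_\Sig|\n u|^2dV_g+2\rho\int_\Sig au\,dV_g+\rho\log\|\xi\|_u^2 .
$$
This functional does not involve $s$, and it does not change when a constant is added to $u$. By the Moser--Trudinger inequality, the Gram matrix of $\langle\cdot,\cdot\rangle_u$ is a real analytic and weakly sequentially continuous function of $u\in H^1(\Sig)$.

The form $\xi_u$ is the point of $\A$ closest to the origin, and $\|\xi_u\|_u=1/\|s\|_u$. It is therefore the only critical point of $J(u,\cdot)$ on $\A$, it is a non-degenerate minimum, and
\begin{equation}\label{eq:IJ}
I(u)=J(u,\xi_u)=\min_\A J(u,\cdot).
\end{equation}
Next, $\|\xi\|_u^2=\max_t(2\Re\xi(t)-\|t\|_u^2)$. Differentiating in $u$, we see that $u$ is a critical point of $J(\cdot,\xi)$ if and only if
\begin{equation}\label{eq:EL}
-\Delta_gu\,dV_g=\rho\left(\frac{|t|^2e^{2u-\phi}}{\|t\|_u^2}-a\,dV_g\right),\qquad\text{where }\ \xi=\langle\,\cdot\,,t\rangle_u .
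\end{equation}
Such a function $u$ is continuous on $\Sig$ and smooth outside $P$. By \eqref{eq:EL}, $u$ solves \eqref{eq:main} if and only if it is a critical point of $J(\cdot,\xi)$ for $\xi=\xi_u$.

\section{Moments of critical points and uniqueness}\label{s:mom}

\noindent Let $u$ and $t$ be as in \eqref{eq:EL}. We fix the additive constant in $u$ by requiring $\|\xi\|_u^2=\rho/4$, and we put
$$
\Phi=\phi-2u,\qquad\quad\beta=\bar t\,e^{-\Phi}.
$$
Then $\beta\,d\zb$ is a $(0,1)$-form with values in $(L^{-1})^r$, and its coefficients are $O(|z|^{-2b_p})$ near each point $p$.

For objects with values in $(L^{-1})^r$ we use the pointwise product $(\zeta,\zeta')=e^\Phi\sum\zeta_i\overline{\zeta_i'}$, the associated norm $|\cdot|$, and the derivative $D=\partial_z+\Phi_z$. Write $\eta=\frac\kappa\pi\,d^2z$. Then \eqref{eq:model} and \eqref{eq:EL} give, outside $P$,
\begin{equation}\label{eq:sys}
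\Phi_{z\zb}=2|\beta|^2+\kappa,\qquad\quad D\beta=0 .
\end{equation}
Moreover $\int|\beta|^2d^2z=\rho/4$, and $\xi(t')=\int t'\cdot\beta\,d^2z$ for all $t'\in\V$. For any metric $e^\Phi$ and any smooth local section $\zeta$, the function $Y=|\zeta|^2$ satisfies
\begin{equation}\label{eq:boch}
Y_z=(D\zeta,\zeta)+(\zeta,\zeta_{\zb}),\qquad Y_{z\zb}=|D\zeta|^2+|\zeta_{\zb}|^2+\Phi_{z\zb}Y+2\Re\big(D(\zeta_{\zb}),\zeta\big).
\end{equation}

The first proposition is a scalar form of the Chern--Weil formula for a subbundle.

\begin{pro}\label{p:nec}
If $J(\cdot,\xi)$ has a critical point, then $4\pi w(\xi)\ge\rho$. If equality holds, then $\eta\equiv0$ and $4|\beta|^2|dz|^2$ is a coaxial metric of curvature $1$.
\end{pro}

\begin{proof}
Suppose that $\xi$ vanishes on $\V(-Z)$, where $Z=\sum n_pp$. Apply Lemma \ref{l:serre} with $E=L^{-1}(Z)$ to each component of $\beta$. We obtain a solution of $\zeta_{\zb}=\beta$ outside $P\cup Z$ such that $Y=|\zeta|^2$ is $O(|z|^{-2(n_p-b_p)})$ near $p\in Z$, and is bounded near all other points.

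Put $A=|D\zeta|$ and $B=|\beta|$. By \eqref{eq:sys} and \eqref{eq:boch},
$$
|Y_z|^2\le Y(A+B)^2,\qquad\quad Y_{z\zb}=A^2+B^2+(2B^2+\kappa)Y .
$$
Hence, outside $P\cup Z$,
\begin{equation}\label{eq:cw}
\big(\log(1+Y)\big)_{z\zb}\ \ge\ B^2+\frac{(A-YB)^2}{(1+Y)^2}+\frac{\kappa Y}{1+Y}.
\end{equation}
The function $\log(1+Y)$ extends subharmonically across $P\setminus Z$. So does $\log(1+Y)+(n_p-b_p)\log|z|^2$ across $p\in Z$. Since the measure $dd^c\log(1+Y)$ has total mass zero, we get
$$
w(Z)\ \ge\ \int_{\Sig\setminus(P\cup Z)}dd^c\log(1+Y)\ \ge\ \frac\rho{4\pi}+\int_\Sig\frac{Y}{1+Y}\,\eta .
$$
This proves the inequality.

Suppose that $4\pi w(Z)=\rho$. Since $\zeta_{\zb}=\beta$, the function $Y$ does not vanish on any open set. Thus $\eta\equiv0$, $r=1$ and $(\log(1+Y))_{z\zb}=|\beta|^2$. By \eqref{eq:sys} the metric $4|\beta|^2|dz|^2$ has curvature $1$. Away from finitely many points, use its developing map as the coordinate $z$, and trivialize $L$ so that $t=dz$. Then $e^{-\Phi}=(1+|z|^2)^{-2}$, and $\zeta=\zb/(1+|z|^2)+f$ with $f$ holomorphic. A computation gives
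$$
1+Y=(1+|z|^2)\big(|f|^2+|1+zf|^2\big).
$$
The logarithm of the last factor is harmonic, so the point $[1+zf:f]$ of the Riemann sphere is constant. The function $4/(1+Y)$ is the squared chordal distance from $z$ to this point. As $Y$ is single valued, the monodromy fixes the point.
\end{proof}

\noindent The function $F$ in the next proof corresponds to Donaldson's distance between Hermitian metrics \cite{don}.

\begin{pro}\label{p:uni}
If $4\pi w(\xi)>\rho$, then modulo constants $J(\cdot,\xi)$ has at most one critical point, and this point is non-degenerate.
\end{pro}

\begin{proof}
\emph{Step 1: two critical points.} Let $(\Phi_0,\beta_0)$ and $(\Phi_1,\beta_1)$ come from two critical points. We use the product and the derivative $D$ of the metric $\Phi=(\Phi_0+\Phi_1)/2$. Set $x=e^{(\Phi_1-\Phi_0)/2}$ and $y=x_z/x$. Equations \eqref{eq:sys} become $D\beta_1=-y\beta_1$, $D\beta_0=y\beta_0$ and
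$$
\Phi_{z\zb}=x|\beta_1|^2+x^{-1}|\beta_0|^2+\kappa,\qquad\quad(\log x)_{z\zb}=x|\beta_1|^2-x^{-1}|\beta_0|^2 .
$$
Both $\beta_0$ and $\beta_1$ represent $\xi$. By Lemma \ref{l:serre} we can write $\beta_1-\beta_0=\zeta_{\zb}$ with $Y=|\zeta|^2$ bounded. For a vector $\gamma$ put
$$
R(\gamma)=|y|^2-2\Re\big(y\,(\gamma,\zeta)\big)+Y|\gamma|^2\ \ge\ |\bar y-(\gamma,\zeta)|^2 .
$$
By \eqref{eq:boch}, the function $F=x+x^{-1}+Y$ satisfies, outside $P$,
$$
F_{z\zb}=|D\zeta|^2+\kappa Y+|x\beta_1-x^{-1}\beta_0|^2+x^{-1}R(x\beta_1)+x\,R(x^{-1}\beta_0).
$$
Being bounded and subharmonic outside a finite set, $F$ is constant. All terms on the right must vanish. With $\beta=\beta_0$ and $\Lambda(x)=x+x^{-1}$ we obtain
\begin{equation}\label{eq:rigid}
D\zeta=0,\qquad\kappa Y=0,\qquad x_{\zb}=(\beta,\zeta),\qquad\Lambda(x)+Y\equiv F .
\end{equation}

\emph{Step 2: the kernel of the Hessian.} Let $x$ belong to this kernel at a critical point $u$. By elliptic regularity $x$ is continuous, and smooth outside $P$. After adding a constant to $x$, we may assume that $\|\xi\|_{u-\e x}$ is stationary at $\e=0$. Let $\dot\beta$ be the derivative at $\e=0$ of the form $\beta$ associated with $u-\e x$ and $\xi$. It annihilates $\V$, so $\dot\beta=\zeta_{\zb}$ with $Y=|\zeta|^2$ bounded. The linearization of \eqref{eq:sys} is
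$$
x_{z\zb}=2x|\beta|^2+2\Re(\dot\beta,\beta),\qquad\quad D\dot\beta=-2x_z\beta .
$$
Define $R$ as before, now with $y=x_z$. Then $F=x^2+Y$ satisfies
$$
F_{z\zb}=|D\zeta|^2+\kappa Y+|\dot\beta+2x\beta|^2+2R(\beta).
$$
So \eqref{eq:rigid} holds again, with $\Lambda(x)=x^2$.

\emph{Step 3: conclusion.} It suffices to prove that \eqref{eq:rigid} forces $\zeta\equiv0$, because then $x$ is constant in both cases. Suppose $\zeta\not\equiv0$. Since $D\zeta=0$ and $Y$ is bounded, $\tau=e^\Phi\bar\zeta$ extends to a non-zero element of $H^0(\Sig,L)^r$. Hence $Y>0$ outside a finite set, so $\eta\equiv0$ and $r=1$. Moreover $Y=\tau\bar\tau e^{-\Phi}$ and $\beta=x_{\zb}/\tau$.

Let $Z=\sum n_pp$ be the divisor of $\tau$. As $Y$ is bounded, $Z$ contains every $p$ with $b_p>0$. Therefore $w(Z)=\deg L-\sum b_j=\rho/2\pi$. The equation $\Lambda=F$ has two simple roots $x_\pm$, and $Y$ tends to zero at the points of $Z$. Thus $Z=Z_++Z_-$, where $x=x_\pm$ on $Z_\pm$. Near $p\in Z_-$ we have $|x-x_-|\le CY$, so
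$$
(x-x_-)/\tau=O(|z|^{n_p-2b_p})=o(|z|^{-1}).
$$
If $t'\in\V(-Z_+)$, Stokes' theorem now gives
$$
\xi(t')=\int_\Sig\big((x-x_-)\,t'/\tau\big)_{\zb}\,d^2z=0 .
$$
In the same way $\xi$ vanishes on $\V(-Z_-)$. Hence $2w(\xi)\le w(Z_+)+w(Z_-)=\rho/2\pi$, contrary to the assumption.
\end{proof}

\section{A general improved inequality}\label{s:im}

\noindent The next proposition holds for all $u$. When $\xi=\xi_u$, its left-hand side is $\log\int\tilde he^{2u}dV_g$.

\begin{pro}\label{p:impr}
Let $0<\gamma<\min\{w(\xi),\rho/2\pi\}$. Then there is $C$ such that
$$
-\log\|\xi\|_u^2\le\frac1{4\pi\gamma}\int_\Sig|\n u|^2dV_g+2\bar u+C\qquad\text{for all }u\in H^1(\Sig).
$$
\end{pro}

\noindent We deduce it from a uniform integrability statement, in the way Moser--Trudinger inequalities are deduced from the $\alpha$-invariant in K\"ahler geometry, see \cite{bb}.

\begin{lem}\label{l:alpha}
Let $\gamma$ be as above. There is $C$ with the following property. For every $\chi\in L^1(\Sig)$ with mean zero and $\gamma\omega+dd^c\chi\ge0$, there exists $t\in\V$ with $\xi(t)=1$ and $\int|t|^2e^{-\phi-\chi}\le C$.
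\end{lem}

\begin{proof}
The statement is unchanged if we add a bounded function to $\phi$. So we may assume that $dd^c\phi=d\,\omega+\sum b_j\delta_{p_j}$, where $d=\rho/2\pi+\int\eta>\gamma$.

By Green's representation, the admissible functions $\chi$ are uniformly bounded from above and form a compact subset of $L^1$. It is thus enough to find a bound along a subsequence of any sequence $\chi_n\to\chi$ converging in $L^1$ and almost everywhere. Define
$$
\nu=\gamma\omega+dd^c\chi,\qquad m_p=\nu(\{p\})+b_p,\qquad S=\{p:\ m_p\ge1\},\qquad Z=\sum_{p\in S}\lfloor m_p\rfloor p .
$$
Then $w(Z)\le\nu(\Sig)=\gamma<w(\xi)$. Hence there is $t\in\V(-Z)$ with $\xi(t)=1$. By Lemma \ref{l:jensen},
\begin{equation}\label{eq:conv}
e^{-\phi-\chi_n}\to e^{-\phi-\chi}\qquad\text{in }L^1_{loc}(\Sig\setminus S).
\end{equation}
By the same lemma and H\"older's inequality, $|t|^2|z|^{-2\e}e^{-\phi-\chi}$ is integrable near each $p\in S$, provided $m_p-\lfloor m_p\rfloor+\e<1$.

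For $\delta>0$ small, let $\psi_\delta$ equal $\e\log(|z|^2+\delta^2)$ times a fixed cut-off function near each point of $S$, and zero elsewhere. Fix $\e>0$ so small that, in addition, $\Omega_\delta=(d-\gamma)\omega+dd^c\psi_\delta$ is positive for all small $\delta$. Let $A_\delta$ be the union of the annuli $\{\delta\le|z|\le2\delta\}$ around $S$. On this set $\Omega_\delta\ge C^{-1}\delta^{-2}\omega$.

Let $\varphi_\delta$ be a cut-off function which vanishes on the discs $\{|z|\le\delta\}$, equals $1$ outside the discs $\{|z|\le2\delta\}$, and has gradient $O(1/\delta)$. Lemma \ref{l:horm}, applied to each component, gives $f_n$ with $\bar\partial f_n=\bar\partial(\varphi_\delta t)$ and
$$
\int_\Sig|f_n|^2e^{-\phi-\chi_n-\psi_\delta}\le C\int_{A_\delta}|t|^2|z|^{-2\e}e^{-\phi-\chi_n},
$$
where $C$ depends neither on $n$ nor on $\delta$. By \eqref{eq:conv}, the right-hand side tends to zero when first $n\to\infty$ and then $\delta\to0$.

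Recall that $\chi_n,\psi_\delta\le C$. If we fix $\delta$ small and take $n$ large, then $t_n=\varphi_\delta t-f_n\in\V$ is close to $t$ in $L^2(e^{-\phi})$, so $|\xi(t_n)|\ge\frac12$. Furthermore $\int|t_n|^2e^{-\phi-\chi_n}$ is bounded, by \eqref{eq:conv} and the last estimate. The sections $t_n/\xi(t_n)$ have the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:impr}]
Let $\chi$ minimize $\frac1{8\pi}\int|\n\chi|^2-\gamma\bar\chi$ on the closed convex set $\{\chi\in H^1:\ \chi\le-2u\}$. Downward variations give $\gamma\omega+dd^c\chi\ge0$. The variation in the direction $-2u-\chi$ gives
$$
\gamma(2\bar u+\bar\chi)\ge\frac1{4\pi}\int_\Sig\n\chi\cdot\n(\chi+2u)\ge-\frac1{4\pi}\int_\Sig|\n u|^2 .
$$
Therefore
$$
2u\le-\chi\le-(\chi-\bar\chi)+2\bar u+\frac1{4\pi\gamma}\int_\Sig|\n u|^2 .
$$
Let $t$ be given by Lemma \ref{l:alpha} for $\chi-\bar\chi$. Since $\|\xi\|_u^{-2}\le\|t\|_u^2$, the conclusion follows.
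\end{proof}

\noindent We can now describe the critical points of $J(\cdot,\xi)$.

\begin{thm}\label{t:dual}
Every critical point of $J(\cdot,\xi)$ is an absolute minimizer. If $4\pi w(\xi)>\rho$, then modulo constants $J(\cdot,\xi)$ is coercive and has exactly one critical point, which is non-degenerate. If $\eta\not\equiv0$, this inequality is also necessary for the existence of a critical point.
\end{thm}

\begin{proof}
If $4\pi w(\xi)>\rho$, Proposition \ref{p:impr} applies with some $\gamma>\rho/4\pi$. So $J(\cdot,\xi)$ is coercive on functions of mean zero, and it attains its minimum. Uniqueness and non-degeneracy follow from Proposition \ref{p:uni}, and necessity from Proposition \ref{p:nec}.

It remains to consider a critical point $u$ when $4\pi w(\xi)=\rho$. Let $\mu=|t|^2e^{2u-\phi}/\|t\|_u^2$ be the probability measure in \eqref{eq:EL}. For $0<\e<1$ keep $L$ and $\phi$, and define new data by
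$$
\rho'=(1-\e)\rho,\qquad\rho'a'\,dV_g=\rho\,a\,dV_g-\e\rho\,\mu,\qquad\eta'=\eta+\frac{\e\rho}{2\pi}\,\mu .
$$
The second identity in \eqref{eq:model} and equation \eqref{eq:EL} remain true, and $4\pi w(\xi)>\rho'$. Hence $u$ minimizes the new functional. We conclude by letting $\e\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:red}}

Models were constructed in Subsection \ref{ss:mod}. If $u_0$ is a solution and $\xi_u=\xi_{u_0}=\xi$, then \eqref{eq:IJ} and Theorem \ref{t:dual} give $I(u)=J(u,\xi)\ge J(u_0,\xi)=I(u_0)$. This is (i).

The divisors with $4\pi w(Z)\le\rho$ form finitely many projective families
$$
\Big\{Z'+\sum_{j\in T}p_j:\ Z'\ge0,\ \deg Z'=n\Big\},\qquad n+\sum_{j\in T}(1-b_j)\le\frac\rho{4\pi}.
$$
For these divisors $\deg Z\le\rho/4\pi+\sum b_j<\deg L$. By the Riemann--Roch theorem, $\dim\V(-Z)$ is constant in each family. The union of the annihilators of the spaces $\V(-Z)$ is therefore an algebraic set, so $\U$ is Zariski open. The rest of (ii) is Proposition \ref{p:nec}.

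For $\xi\in\U$ let $u(\xi)$ be the minimizer of $J(\cdot,\xi)$ with mean zero, and set $M(\xi)=J(u(\xi),\xi)$. By Theorem \ref{t:dual} and the implicit function theorem, $u(\xi)$ and $M$ are real analytic. By \eqref{eq:IJ}, $I(u)\ge M(\xi_u)$.

Consider $J$ on $\{\bar u=0\}\times\U$. Its critical points are the pairs with $u=u(\xi)$ and $\xi=\xi_u$. They correspond bijectively both to the solutions with moments in $\U$ and to the critical points of $M$, with the same critical values. At such a pair, the two diagonal blocks of the Hessian of $J$ are positive definite and invertible. The Hessians of $I$ and $M$ are the two Schur complements, so all three have the same index and nullity. \qed

\subsection{Proof of Theorem \ref{t:onofri} and Corollary \ref{c:disc}}

Let $K$ be the curvature of $g_0$, and let $\rho$ be its area. Take $\tilde h\,dV_g=dA$ and $a\,dV_g=dA/\rho$. The construction in Subsection \ref{ss:mod} gives $\eta_0=\frac1{2\pi}(K-1)\,dA\ge0$. We may therefore use the minimal model, whose data have the regularity allowed in Section \ref{s:pr}.

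The elements of $\V$ are the products $fs_0$ with $f$ as in \eqref{eq:mom}. So \eqref{eq:mom} means that $\xi_u=\xi_0$, and \eqref{eq:onofri} means that $I(u)\ge I(0)$. Since $0$ is a solution, the inequality follows from Theorem \ref{t:dual}. By the same theorem, equality holds exactly when $u$ is a critical point of $J(\cdot,\xi_0)$, that is, when
$$
-\Delta_{g_0}u+1=\frac{e^{2u}}{\fint e^{2u}dA}.
$$
For $K\equiv1$ this says that $e^{2u}g_0$ has constant curvature. Unless $g_0$ is a coaxial metric of curvature $1$, Propositions \ref{p:nec} and \ref{p:uni} show that $u$ is constant. This proves Theorem \ref{t:onofri}.

For the corollary, put $\theta=1+\alpha$ and consider on the Riemann sphere the metric
$$
g_0=\frac{4\theta^2|z|^{2\alpha}}{(1+|z|^{2\theta})^2}\,|dz|^2 ,
$$
which has curvature $1$ and area $4\pi\theta$. Extend $u$ by zero, and let $v=\log(1+\min\{|z|^{2\theta},|z|^{-2\theta}\})$. The functions $f$ in \eqref{eq:mom} are spanned by the $z^j$ with $|j|\le\lceil\alpha\rceil$, so $u+v$ satisfies \eqref{eq:mom}. Direct computations give
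\begin{gather*}
\fint e^{2(u+v)}dA=1+\frac\theta\pi\int_B|z|^{2\alpha}e^{2u},\qquad\int_B\n u\cdot\n v=-\int_B u\,dA,\\
\fint|\n v|_{g_0}^2dA=2\log2-1,\qquad2\fint v\,dA=2-2\log2 .
\end{gather*}
Thus \eqref{eq:onofri} for $u+v$ is the desired inequality. For $u=\log\frac{1+T}{1+T|z|^{2\theta}}$ its two sides are $\log(2+T)$ and $\log(1+T)+\frac1{1+T}$. Letting $T\to\infty$ shows that the constants are optimal. \qed

\section{Existence and non-existence of electroweak vortices}\label{s:ex}

\subsection{Proof of Theorem \ref{t:class}}

Since $K_\Sig$ is trivial, we can take $\V=H^0(\Sig,L)$ and $P=\emptyset$. Let $\rho=4\pi\lambda$, and let $\phi$ satisfy $dd^c\phi=N\omega$. On pairs of functions with mean zero, consider
$$
E_\xi(u,\psi)=\int_\Sig|\n u|^2+\rho\log\|\xi\|_u^2+\frac c{1-c}\int_\Sig|\n\psi|^2+(4\pi N-2\rho)\log\int_\Sig e^{\psi-u}.
$$
Define $t$ by $\xi=\langle\cdot,t\rangle_u$, and put
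$$
U=2\rho\,\frac{|t|^2e^{2u-\phi}}{\|t\|_u^2},\qquad\quad H=(4\pi N-2\rho)\frac{e^{\psi-u}}{\int_\Sig e^{\psi-u}} .
$$
The Euler--Lagrange equations of $E_\xi$ are
$$
-2\Delta u=U+H-\frac{4\pi N}{|\Sig|},\qquad\quad\Delta\psi=\frac{1-c}{2c}(H-\bar H).
$$
By the definition of $\lambda$ they are equivalent to \eqref{eq:ew}, with vortices at the zeros of $t$. Conversely, a solution as in the statement determines $u$, $\psi$ and $[\xi]$ through these formulas. We must therefore show that $E_\xi$ has exactly one critical point if $w(\xi)>\lambda$, and none otherwise.

Suppose $w(\xi)>\lambda$. The last term of $E_\xi$ is bounded from below by Jensen's inequality. Theorem \ref{t:dual}, with $a=1/|\Sig|$ and $\eta=(N-2\lambda)\omega$, then shows that $E_\xi$ is coercive. So it has a minimizer.

Conversely, let $(u_0,\psi_0)$ be any critical point, with Higgs density $H_0$. Define $J$ using the data
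$$
2\rho\,a=\frac{4\pi N}{|\Sig|}-H_0,\qquad\quad\eta=\frac{H_0}{4\pi}\,dV_g>0 .
$$
Then $u_0$ is a critical point of $J(\cdot,\xi)$. By Theorem \ref{t:dual}, $w(\xi)>\lambda$ and $u_0$ is the only minimizer of $J(\cdot,\xi)$. The difference $E_\xi(u,\psi)-J(u,\xi)$ is convex in $(u,\psi)$ and strictly convex in $\psi$, and $(u_0,\psi_0)$ is one of its critical points. Hence $(u_0,\psi_0)$ is the only minimizer of $E_\xi$, which proves uniqueness.

Finally, the algebraic set $\{\xi:\ w(\xi)\le\lambda\}$ has dimension at most $2\lfloor\lambda\rfloor<N$, so its complement is not empty. \qed

\subsection{The mass of a bubble}

The Higgs density stays smooth when $U$ blows up. This leads to an expansion of the mass without logarithmic term. Its coefficient plays the role of the quantity used in \cite{ccl} for the scalar equation.

\begin{lem}\label{l:bubble}
Let $(U_n,H_n)$ solve \eqref{eq:ew} without vortices on discs exhausting $\C$. Assume that $H_n\le1$ and $\int(U_n+1-H_n)\le C$. Assume also that $U_nH_n^2=\e_ne^{y_n}$, with $\e_n$ bounded and $y_n$ locally uniformly bounded. Put $v_n=H_ne^{-y_n/2}$, so that $U_n=\e_nv_n^{-2}$.

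Then, along a subsequence, $H_n$, $y_n$ and $v_n$ converge in $C^\infty_{loc}(\C)$. The limit $v$ has finitely many zeros, and it has none unless $\e_n\to0$. Near a zero $q$ we have $v\sim\sigma|z-q|^2$ with $\sigma>0$, and for all small $\delta$
\begin{equation}\label{eq:mass}
\limsup_{n\to\infty}\left|\frac1{\e_n}\Big(\int_{B_\delta(q)}U_n-8\pi\Big)+\frac\pi{\sigma^2\delta^2}\right|\le C\delta .
\end{equation}
\end{lem}

\begin{proof}
The system becomes
\begin{equation}\label{eq:vy}
\Delta\log v_n=\tfrac12\big(\e_nv_n^{-2}+H_n\big),\qquad\quad c\,\Delta y_n=(1-c)H_n-1 .
\end{equation}
The subharmonic functions $\log v_n$ are locally bounded from above. They cannot tend to $-\infty$, because $\int(1-H_n)\le C$. So they converge in $L^1_{loc}$ along a subsequence. By Lemma \ref{l:jensen}, $v_n^{-2}$ is bounded in $L^2_{loc}$ outside a finite set $S$. Elliptic estimates then bound $\log v_n$ and $y_n$ in $C^\infty_{loc}(\C\setminus S)$.

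Let $Q_n=(v_n)_{zz}/v_n$. From \eqref{eq:vy} we obtain
$$
8(Q_n)_{\zb}=3(H_n)_z-H_n(y_n)_z,
$$
an equation in which $U_n$ does not appear. Fix $2<p<\infty$ and suppose that $H_n$ is bounded in $W^{j,p}_{loc}(\C)$, as is true for $j=0$. Then $y_n$ is bounded in $W^{j+2,p}_{loc}$. Since $Q_n$ is already controlled away from $S$, the last equation bounds it in $W^{j,p}_{loc}(\C)$. The elliptic equation $(v_n)_{zz}=Q_nv_n$ now bounds $v_n$, and hence $H_n$, in $W^{j+2,p}_{loc}(\C)$. By induction, all these functions converge in $C^\infty_{loc}(\C)$ along a subsequence.

The zeros of $v$ lie in $S$. They have finite order, since $\log v$ is subharmonic. At a zero, the leading homogeneous part of $v$ is non-negative and is annihilated by $\partial_z^2$ and $\partial_{\zb}^2$. It is therefore $\sigma|z-q|^2$ with $\sigma>0$.

Move the origin to a local minimum point of $v_n$ converging to $q$. Put $\tau_n=v_n(0)\to0$ and $\sigma_n=(v_n)_{z\zb}(0)\to\sigma$. Evaluating \eqref{eq:vy} at the origin gives
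$$
\e_n=8\sigma_n\tau_n+O(\tau_n^3).
$$
Next we differentiate $(v_n)_{zz}=Q_nv_n$ at the origin. All derivatives of $v_n$ of order three and four are $O(\tau_n)$ there, except $(v_n)_{zzz\zb}=Q_n(0)\sigma_n+O(\tau_n)$ and its conjugate. Hence
$$
v_n=\tau_n+\sigma_n|z|^2+\Re\big(Q_n(0)z^2\big)\Big(\tau_n+\frac{\sigma_n}3|z|^2\Big)+O\big(\tau_n|z|^3+|z|^5\big).
$$
The average of $v_n^{-2}$ over a small circle about the origin is thus $(\tau_n+\sigma_n|z|^2)^{-2}(1+O(|z|^3))$. Integrating,
$$
\int_{B_\delta(0)}U_n=\frac{\pi\e_n}{\sigma_n\tau_n}-\frac{\pi\e_n}{\sigma_n(\tau_n+\sigma_n\delta^2)}+O(\e_n\delta).
$$
The first term is $8\pi+O(\e_n^2)$. Moving the center back to $q$ changes the integral by $o(\e_n)$, and \eqref{eq:mass} follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:nonex}}

Suppose that solutions exist along a sequence $N\to\infty$. We pass to subsequences freely and omit the index $N$. We have $\Sig=\C/\ell(\Z+i\Z)$ with $\ell^2=4\pi N-8\pi k(1-c)$, and we place the vortex at $\ell(1+i)/2$. On $\Sig$, $|z|$ denotes the distance from the origin. By the maximum principle, $V=1-H$ takes values in $[0,1]$. Moreover
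$$
\int_\Sig U=8\pi k,\qquad\quad\int_\Sig V=8\pi kc .
$$

\emph{Step 1: the Green function.} Let $G$ solve $-\Delta G=\delta_0-1$ on the unit square torus, and put $\mathcal G(x)=G(x_1-\frac12,x_2-\frac12)$. On the cylinder $\{0<x_1<\frac12\}$ the function $\partial_1\mathcal G$ is harmonic. It vanishes on the boundary away from the pole, and its lower limit at the pole is zero. So it is positive. Comparison with linear functions on each half of the cylinder gives $\partial_1\mathcal G\ge C^{-1}\sin2\pi x_1$ there. By symmetry the same holds in the variable $x_2$, and $\mathcal G=\mathcal G(0)+|x|^2/4+O(|x|^4)$ near $0$. Note also that $\sum_i\sin(2\pi x_i)\,\partial_i\mathcal G\to1$ at the pole.

With $x=z/\ell$, define
$$
\Theta(z)=-4\pi N\big(\mathcal G(x)-\mathcal G(0)\big),\qquad\quad X_0(z)=-\ell\,(\sin2\pi x_1,\sin2\pi x_2).
$$
Let $e_0=0$, $e_1=\ell/2$ and $e_2=i\ell/2$, and let $d(z)$ be the distance from $z$ to these three critical points of $\Theta$. The facts above give, uniformly in $N$,
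\begin{equation}\label{eq:theta}
\Theta\le-C^{-1}|z|^2,\qquad X_0\cdot\n\Theta\ge C^{-1}d^2,\qquad|X_0|\le Cd,\qquad|\n X_0|\le C .
\end{equation}
Furthermore $\Theta\to-|z|^2/4$ in $C^\infty_{loc}$, and $\Theta-\Theta(e_i)$ is bounded on discs of fixed radius about $e_i$.

Let $\Gamma$ be the integral operator with kernel
$$
\Gamma(z,z')=G\Big(\frac{z-z'}\ell\Big)+\frac1{2\pi}\log\frac{1+|z'|}\ell=\frac1{2\pi}\log\frac{1+|z'|}{|z-z'|}+O(1).
$$
We have $|\n_z\Gamma|\le C/|z-z'|$, so $|\n\Gamma V|\le C$. By the triangle inequality,
\begin{equation}\label{eq:gamma}
-\log(1+|z|)-C\le2\pi\Gamma(z,z')\le\log(1+|z|)+\log^+\frac1{|z-z'|}+C .
\end{equation}
The system \eqref{eq:ew} says that, for some number $\e=\e(N)>0$,
\begin{equation}\label{eq:rep}
U=\e\,e^{\Theta+\Gamma U-\Gamma V},\qquad\quad2\log H=c^{-1}\Gamma V-\Gamma U+\text{const}.
\end{equation}
By \eqref{eq:gamma}, $U\ge\e/C$ on each fixed disc about $0$. In particular $\e$ is bounded.

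\smallskip

\emph{Step 2: localization.} For a smooth vector field $X$, the identity $\int\div(UX)=0$ reads
\begin{multline}\label{eq:virial}
\int_\Sig U\big(\div X+X\cdot\n\Theta-X\cdot\n\Gamma V\big)\\
+\frac12\iint\big(X(z)-X(z')\big)\cdot\n_z\Gamma(z,z')\,U(z)U(z')=0 .
\end{multline}
Take $X=X_0$. By \eqref{eq:theta} we get $\int Ud^2\le C+C\int Ud$, hence $\int Ud^2\le C$. So there is a fixed $R_0$ with $\int_{\{d>R_0\}}U\le\pi$.

If $d(z)\ge R_0+2$, then \eqref{eq:theta}--\eqref{eq:rep} and Lemma \ref{l:jensen} bound $U$ in $L^2(B_1(z))$. Inserting this bound in \eqref{eq:rep} once more, we find fixed $R_1,c_1>0$ such that
\begin{equation}\label{eq:tail}
U(z)\le C\e\,e^{-c_1|z|^2}\qquad\text{whenever }d(z)\ge R_1 .
\end{equation}

Near $e_i$ write $UH^2=\e_ie^{y}$ with $y(e_i)=0$. By \eqref{eq:rep}, $y$ differs from $\Theta+(c^{-1}-1)\Gamma V$ by a constant, so it is bounded on fixed discs about $e_i$. Since $H\le1$, estimate \eqref{eq:tail} gives $\e_0\le C\e$ and $\e_1,\e_2=o(\e)$. A large fixed disc about $0$ contains a point where $H\ge\frac12$, so also $\e_0\ge\e/C$.

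Lemma \ref{l:bubble} therefore applies around each $e_i$. By \eqref{eq:mass} and \eqref{eq:tail}, the limits have no zeros at distance greater than $R_1$ from $e_i$. For $i=1,2$, it follows that the integral of $U$ over $B_{R_1+1}(e_i)$ is a multiple of $8\pi$ up to $O(\e_i)$. If $\Sig'$ is the complement of these two discs, then
\begin{equation}\label{eq:quant}
\int_{\Sig'}U=8\pi j+o(\e_0)\qquad\text{for some integer }j .
\end{equation}
The left-hand side is at least $\e_0/C$, so $j\ge1$.

\smallskip

\emph{Step 3: the limit at the origin.} From now on $H$, $V$, $y$, $v$ denote the limits on $\C$ given by Lemma \ref{l:bubble} around $e_0$. Let $\mu$ be the weak limit of $U$ on $\C$. By \eqref{eq:tail} and \eqref{eq:quant}, its mass is $\mathfrak m=8\pi j$. Either $\mu$ has a smooth positive density, or $\e_0\to0$ and $\mu$ consists of atoms of mass $8\pi$ at the zeros of $H$. In both cases
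\begin{equation}\label{eq:lim}
2\Delta\log H=\mu-V/c .
\end{equation}
By \eqref{eq:rep} and \eqref{eq:tail}, $\n\log H$ is bounded outside a compact set. As $V$ is integrable, it tends to zero at infinity. Comparison with $Ce^{-|z|/4}$ in \eqref{eq:lim}, followed by gradient estimates, shows that $\log H$ and its gradient decay exponentially. In particular $\int V=c\mathfrak m$.

Set
$$
f(z)=\frac{|z|^2}2-\frac1{2\pi}\int_\C\frac{z\cdot(z-z')}{|z-z'|^2}\,V(z')\,d^2z' ,
$$
where the dot is the real scalar product. In \eqref{eq:virial} take $X=\varphi(z/T)\,z$, with $\varphi$ a cut-off function equal to $1$ near $0$. Let first $N\to\infty$ and then $T\to\infty$. Using \eqref{eq:tail} we obtain
\begin{equation}\label{eq:poho}
2\mathfrak m-\frac{\mathfrak m^2}{4\pi}=\int_\C f\,d\mu .
\end{equation}
We have $\Delta f=\div(zH)$, so $\int\log H\,\Delta f=-\int z\cdot\n H=-2c\mathfrak m$. Symmetrizing the double integral gives $\int fV=\frac12\int|z|^2V-(c\mathfrak m)^2/4\pi$. Hence, by \eqref{eq:lim},
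\begin{equation}\label{eq:f}
\int_\C f\,d\mu=\frac1{2c}\int_\C|z|^2V-4c\mathfrak m-\frac{c\mathfrak m^2}{4\pi}.
\end{equation}

\emph{Step 4: symmetrization.} We show by the classical level set method that \eqref{eq:f} is non-negative. For $0<\tau<1$ let
$$
A(\tau)=|\{H<\tau\}|,\qquad\quad B(\tau)=\int_{\{H<\tau\}}V .
$$
The function $H$ is non-constant, and by \eqref{eq:vy} it is real analytic outside its zeros. So $A$ and $B$ are continuous, and $\tau\,dA=dA-dB$. For almost every $\tau$, the isoperimetric inequality, the coarea formula and \eqref{eq:lim} give
\begin{equation}\label{eq:iso}
4\pi A\le A'\int_{\{H=\tau\}}|\n H|=\frac{\tau A'}{2c}\big(c\,\mu(\{H<\tau\})-B\big)\le\frac{\tau A'}{2c}(c\mathfrak m-B).
\end{equation}
Since $\int_0^1A\,d\tau=\int V=c\mathfrak m$, integration yields
$$
8\pi c^2\mathfrak m\le\int(c\mathfrak m-B)(dA-dB)=\int A\,dB-\frac{c^2\mathfrak m^2}2 .
$$
If $V^*$ is the symmetric decreasing rearrangement of $V$, then
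$$
\int A\,dB=\pi\int_\C|z|^2V^*\le\pi\int_\C|z|^2V,
$$
with equality only if $V=V^*$. This proves that \eqref{eq:f} is non-negative.

By \eqref{eq:poho} we get $\mathfrak m\le8\pi$. Therefore $j=1$, and all the inequalities of this step are equalities. The last one in \eqref{eq:iso} shows that $\mu$ has bounded support, so $\e_0\to0$ and $H$ has exactly one zero. As $V=V^*$, the function $H$ is radial and this zero is the origin.

\smallskip

\emph{Step 5: conclusion.} The function $y$ is the sum of $-|z|^2/4$, a multiple of the logarithmic potential of $V$, and a constant. So $y$ and $v$ are radial. By \eqref{eq:vy}, the radial function $\log(v/\sigma|z|^2)$ has Laplacian $H/2$, and it vanishes at the origin. Hence $v>\sigma|z|^2$ for $z\ne0$. By \eqref{eq:mass}, \eqref{eq:tail} and dominated convergence,
$$
\limsup_{N\to\infty}\frac1{\e_0}\Big(\int_{\Sig'}U-8\pi\Big)\le\int_{\{|z|>\delta\}}\Big(\frac1{v^2}-\frac1{\sigma^2|z|^4}\Big)+C\delta .
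$$
The right-hand side is negative for $\delta$ small. This contradicts \eqref{eq:quant}. \qed

\end{document}
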